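\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\trn}[1]{|\!|\!|#1|\!|\!|}

\title{Renormalized friction in the small-mass limit of two-dimensional
stochastic wave equations driven by white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the small-mass limit of a two-dimensional wave equation with
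state-dependent friction, when the forcing converges to space-time white noise.
The problem is scaling critical, and we treat the weak coupling regime with an
arbitrary coupling constant. If the noise is cut off at wavelength $\e$ and the
mass is $\e^{2a+o(1)}$, the stationary solutions converge to that of a stochastic
heat equation with a renormalized friction. This friction depends on $a\wedge1$
and is given by a Gaussian variational problem followed by the logarithmic
diffusion equation. We also identify the one-point statistics and the nonlinear
macroscopic evolution in a bounded domain. It follows that the
Smoluchowski--Kramers approximation gives the correct limit for $a\geq1$, and in
general a wrong one for every $a<1$. For zero mass, we obtain the scaling limit of
a critical quasilinear stochastic heat equation.
\end{abstract}

\section{Introduction}

The subject of this paper is the stochastic damped wave equation
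\begin{equation}\label{wave}
\mu\,\partial_t^2u+\gamma(u)\,\partial_tu=\Delta u+f(x,u)+\delta\,\partial_tW^\e
\end{equation}
in two space dimensions, on the torus or on a bounded domain with Dirichlet
boundary conditions. The friction $\gamma$ is smooth and takes values in an
interval $[\gamma_0,\gamma_1]\subset(0,\infty)$, the reaction term $f$ is Lipschitz,
and $\partial_tW^\e$ is a space-time white noise from which the wavelengths below $\e$
have been removed.

One may think of $u$ as the height of a membrane of density $\mu$, in a medium
whose viscosity varies with the height. The Smoluchowski--Kramers approximation
consists in neglecting inertia when $\mu$ is small, that is, in replacing
\eqref{wave} by the quasilinear equation
\begin{equation}\label{heat}
\partial_tg(u)=\Delta u+f(x,u)+\delta\,\partial_tW^\e,\qquad g(r):=\int_0^r\gamma(r')\,dr'.
\end{equation}

For fixed $\e$ this is well justified. For constant friction we refer to
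\cite{CF1,CF2,BL} on bounded time intervals and to \cite{CGH,Ng} for invariant
measures. State-dependent friction was studied in finite dimension in
\cite{FH,HMVW}. Cerrai and Xi \cite{CXi} proved the convergence of \eqref{wave} to
\eqref{heat} on bounded time intervals (see \cite{CD} for systems). Cerrai and Xie
\cite{CXie} then showed that the approximation persists in the stationary regime.
Namely, if the Lipschitz constant of $f$ and the first Dirichlet eigenvalue satisfy
\begin{equation}\label{small}
L_f<\alpha_1\gamma_0/\gamma_1,
\end{equation}
and if $\nu_{\mu,\e}$ is the law of $u(0)$ for a stationary solution of
\eqref{wave}, then
\begin{equation}\label{CXlimit}
\lim_{\mu\to0}\mathcal W(\nu_{\mu,\e},\nu_{0,\e})=0,
\end{equation}
where $\mathcal W$ is the Wasserstein distance of the $H^{-1}$ norm.

These results on variable friction require a noise of finite trace, whereas
thermal noise is white in space. For white noise in two dimensions, the
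approximation was established by Fukuizumi, Hoshino and Inui \cite{FHI} and by Zine
\cite{Zine} (see also \cite{CLL}), but only with constant friction. When $\gamma$
is not constant, the noise-induced drift that It\^o's formula produces in
\eqref{heat} diverges as $\e\to0$. Moreover, \eqref{heat} is then scaling
critical, so that the theories of quasilinear singular equations \cite{OW,GH} do
not apply. To our knowledge its limit was unknown, even without inertia.

\medskip

Here we determine the joint limit $\mu,\e\to0$. We take
$\delta^2=4\pi\Lambda/\log(1/\e)$, with $\Lambda>0$ arbitrary. This is the scaling
for which $u(t,x)$ has fluctuations of order one, and so explores the variations of
$\gamma$. The answer depends on the exponent
\begin{equation}\label{exponent}
a=\lim\frac{\log\max(\mu,\e^2)}{\log\e^2}\in[0,1].
\end{equation}
In its simplest form, our result says that for every $b\in\R$ the stationary
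solution of
\[
\mu\,\partial_t^2v+\gamma(b+\delta v)\,\partial_tv=\Delta v-v+\partial_tW^\e
\]
on the torus converges to the stationary solution of
\begin{equation}\label{EW}
\Gamma_a(b)\,\partial_tv=\Delta v-v+\partial_tW,
\end{equation}
where $\partial_tW$ is space-time white noise. The friction $\Gamma_1$, which
corresponds in particular to $\mu=0$, is the value at $q=\Lambda$ of the solution of the
logarithmic diffusion equation
\[
\partial_q\Gamma=\tfrac12\,\partial_r^2\log\Gamma,\qquad\Gamma(0,\cdot)=\gamma .
\]
For $a<1$, the initial portion of this flow, of length $(1-a)\Lambda$, is replaced
by a single self-consistent Gaussian average. In a bounded domain, the solution of
\eqref{wave} converges weakly to that of
$\Gamma_a(u)\,\partial_tu=\Delta u+\bar f(x,u)$, with an explicit $\bar f$.
The functions $\Gamma_a$ are pairwise distinct whenever $\gamma$ is not constant and has
a limit at $+\infty$. Thus the small-mass and the white noise limits do not
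commute, \eqref{CXlimit} is not uniform in $\e$, and inertia can be neglected
only for $\mu\leq\e^{2-o(1)}$. A competition between the mass and the correlation
\emph{time} of the noise is known in finite dimension \cite{Fr}. The present
effect is a spatial one.

\medskip

The proof treats two ranges of scales separately. A wave of length much smaller
than $\sqrt\mu$ travels a distance of order $\sqrt\mu$ before it is damped, and so it
feels only an average friction. We show that the superposition of these waves is
Gaussian, because their nonlinear interactions have spectrum far from the light
cone.

Above $\sqrt\mu$, let $X$ and $Y$ be the local averages of $u$ and $g(u)$. As
functions of the logarithm of the scale they behave as martingales, and a local energy
balance prescribes their cross variation. We prove that this information alone
determines them. If $\cG$ is convex and solves
$\partial_q\cG=\frac12\log\partial_r^2\cG$, so does its Legendre transform $\cG^*$,
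and the expectation of the gap $\cG(X)+\cG^*(Y)-XY\geq0$ cannot increase with the scale, up to
a vanishing error. The gap vanishes at the smallest scale, and hence at the largest. No
expansion in $\Lambda$ or in the oscillation of $\gamma$ is involved, and the
invariant measure need not be known.

The logarithmic attenuation, and the description of one-point statistics by a
diffusion in the logarithm of the scale, come from the work on the
\emph{semilinear} heat equation by Caravenna, Sun and Zygouras \cite{CSZ}, Dunlap
and Gu \cite{DG}, and Dunlap and Graham \cite{DGr}. The variable
$g(u)+\mu\partial_tu$ and the use of $H^{-1}$ come from \cite{CXi,CXie}. We also use
the monotonicity argument of Minty \cite{Minty} and compensated compactness in
the spirit of Murat and Tartar \cite{Tartar}. The equation for $\cG$ has appeared
in an unrelated martingale control problem \cite{BB,GHPR}.

\section{Notations and assumptions}

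We set $\T^2=(\R/2\pi\mathbb Z)^2$ and $A=1-\Delta$, and we write Fourier series as
$F=\sum_kF_ke^{ik\cdot x}$. We fix a smooth domain $\cO$ with closure in
$(0,2\pi)^2$, viewed as a subset of $\T^2$. The eigenvalues and eigenfunctions of its
Dirichlet Laplacian are $-\al_i$ and $e_i$, and they define the spaces
$H=L^2(\cO)$, $H^1$, $H^{-1}$ and $H^{-2}$ in the usual way. Space-time integrals are denoted by
$\langle F,\psi\rangle$, and $N$ is a standard Gaussian variable.

Let $(\Omega,\mathcal F,\mathbb P)$ be the canonical space of a white noise
$\partial_tW$ on $\R\times\T^2$, enlarged when needed to carry independent
initial data. The projection of $W$ on the modes $|k|\leq1/\e$ is $W^\e$. Note
that $\E|W_k(t)|^2=|t|/4\pi^2$.

Evaluating a random variable $F$ on the translates of the noise gives a field
$F(t,x)$. We call such fields \emph{homogeneous}, identify them with $F=F(0,0)$,
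and write $\|F\|_p$ for their norm in $L^p(\Omega)$. Translations are unitary on
$L^2(\Omega)$. Hence each $F\in L^2(\Omega)$ has a spectral measure on the frequencies
$(\tau,k)\in\R\times\mathbb Z^2$, and for a Fourier multiplier $m$ the number
$\|mF\|_2^2$ is the integral of $|m|^2$ against this measure. We say that a bounded family in
$L^2(\Omega)$ \emph{lives on} a set of frequencies, possibly depending on $\e$, if
its spectral mass outside this set tends to zero.

We shall use the following form of Rademacher's theorem and of the Gaussian Poincar\'e
inequality (\cite{ES} and \cite[Chapter 5]{Bog}). Suppose that, for each
$\ell\in L^2(\R\times\T^2)$, adding $\ell$ to the white noise changes a random
variable $Z$ by at most $C\|\ell\|_{L^2}$, almost surely. Then $Z$ has a Malliavin
derivative $DZ$, its difference quotients in the direction $\ell$ converge in
probability to $\langle DZ,\ell\rangle$, and
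\begin{equation}\label{Poincare}
\|DZ\|_{L^2}\leq C,\qquad\operatorname{Var}Z\leq\E\|DZ\|_{L^2}^2 .
\end{equation}

\subsection{Assumptions}

\begin{Hypothesis}\label{H1}
The function $\gamma$ belongs to $C_b^\infty(\R)$, the space of functions that are bounded
with all their derivatives, and $0<\gamma_0\leq\gamma\leq\gamma_1$.
\end{Hypothesis}

\begin{Hypothesis}\label{H2}
The function $f:\cO\times\R\to\R$ is measurable, $f(\cdot,0)$ is bounded, and
$f(x,\cdot)$ is $L_f$-Lipschitz for every $x$.
\end{Hypothesis}

\begin{Hypothesis}\label{H3}
The parameter $\e$ tends to zero along a sequence, and
$\delta^2=4\pi\Lambda/\log(1/\e)$ for a fixed $\Lambda>0$. The mass
$\mu=\mu_\e\in[0,1]$ tends to zero, and the limit $a$ in \eqref{exponent} exists.
\end{Hypothesis}

These hypotheses are in force throughout. Unless stated otherwise, limits are taken as $\e\to0$,
and $c$ is a constant independent of $\e$. For $\mu=0$, equation \eqref{wave} means
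\eqref{heat}.

\section{The main results}

\subsection{Stationary solutions}

With $\eta=g(u)+\mu\,\partial_tu$, equation \eqref{wave} becomes
\begin{equation}\label{system}
d\eta=\big(\Delta u+f(\cdot,u)\big)\,dt+\delta\,dW^\e,\qquad\mu\,\partial_tu=\eta-g(u).
\end{equation}
This system is well posed, both on $\cO$ and on $\T^2$. For $\mu>0$ it is a Lipschitz
perturbation of the linear wave equation in $L^2\times H^{-1}$ \cite{DPZ}. For
$\mu=0$ it is a monotone equation for $\eta$ in $H^{-1}$, with $u$ square
integrable in space and time \cite{KR}. On the torus we consider
\begin{equation}\label{torus}
d\eta=-A(U-b)\,dt+\delta\,dW^\e,\qquad\mu\,\partial_tU=\eta-g(U).
\end{equation}
The field $v$ of the introduction is $(U-b)/\delta$.

\begin{Proposition}\label{exist}
For every $b\in\R$, system \eqref{torus} has an adapted homogeneous solution
$U^b=U_\e^b\in L^2(\Omega)$, which attracts all other solutions. Adding
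$\ell\in L^2(\R\times\T^2)$ to the white noise changes $U^b$ by at most
$c\,\delta\|\ell\|_{L^2}$ in $L^2(\R\times\T^2)$, almost surely.
\end{Proposition}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(\T^2)$ and $\|\cdot\|_{-1}=\|A^{-1/2}\cdot\|$.
Let $(w,\theta)$ be the difference of two solutions $(U,\eta)$ whose noises differ
by $\ell$. We have
\begin{align*}
\frac d{dt}\big(\|\theta\|_{-1}^2+\mu\|w\|^2\big)&\leq-2\gamma_0\|w\|^2+2\delta\|\ell\|\,\|\theta\|_{-1},\\
\frac d{dt}\,\mu\langle\theta,w\rangle_{-1}&\geq\tfrac12\|\theta\|_{-1}^2-c\|w\|^2-\delta^2\|\ell\|^2 .
\end{align*}
Subtracting a small multiple of the second functional from the first, we obtain a
quantity $\mathcal E$, equivalent to $\|\theta\|_{-1}^2+\mu\|w\|^2$, such that
\[
\mathcal E'\leq-c^{-1}\big(\mathcal E+\|w\|^2\big)+c\,\delta^2\|\ell\|^2 .
\]
For $\ell=0$ this is an exponential contraction. Hence the solutions started from
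zero at time $-T$ converge in mean square as $T\to\infty$, and the limit is
adapted and commutes with translations. For general $\ell$, we integrate from $-T$ to
$+\infty$ and let $T\to\infty$.
\end{proof}

\subsection{The renormalized coefficients}

Let $\mathcal P(r)=\int_0^rg$. We set $\cK_0=\mathcal P$ and, for $t>0$,
\begin{equation}\label{K}
\cK_t(r)=\min_{\varsigma>0}\Big\{\E\,\mathcal P\big(r+\varsigma\sqrt t\,N\big)-t\big(\log\varsigma+\tfrac12\big)\Big\}.
\end{equation}
The expression in braces is uniformly convex in $(r,\varsigma)$. By Gaussian
integration by parts, the minimizer $\varsigma_t(r)$ is the unique solution of
\begin{equation}\label{selfconsistent}
\varsigma^2\,\E\,\gamma\big(r+\varsigma\sqrt t\,N\big)=1 .
\end{equation}
It lies in $[\gamma_1^{-1/2},\gamma_0^{-1/2}]$, and $\varsigma_t\in C_b^\infty$ by the
implicit function theorem. Moreover, with $\varsigma=\varsigma_t(r)$,
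\begin{equation}\label{Kpp}
\cK_t''(r)=\min_{y\in\R}\Big\{\E\big[\gamma(r+\varsigma\sqrt t\,N)\,(1+yN)^2\big]+y^2/\varsigma^2\Big\}\in[\gamma_0,\gamma_1],
\end{equation}
and $\cK_t''\in C_b^\infty$. We now take $t=(1-a)\Lambda$ and define
\[
\sigma(r)=\sqrt t\,\varsigma_t(r),\qquad\varphi^\flat(r)=\E\,\varphi\big(r+\sigma(r)N\big),
\]
with $\sigma=0$ if $a=1$. Differentiating \eqref{K} gives $\cK_t'=g^\flat$.

Next, let $\Gamma$ solve
\begin{equation}\label{logdiff}
\partial_q\Gamma=\tfrac12\,\partial_r^2\log\Gamma,\qquad\Gamma(0,\cdot)=\cK_{(1-a)\Lambda}'' .
\end{equation}
This problem is uniformly parabolic. It has a unique classical solution with
values in $[\gamma_0,\gamma_1]$, and all its derivatives are bounded for bounded $q$
\cite[Theorems V.8.1 and IV.5.1]{LSU}. Primes will denote derivatives in $r$. The
function
\[
\cG(q,r)=\cK_{(1-a)\Lambda}(r)+\frac12\int_0^q\log\Gamma(p,r)\,dp
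\]
satisfies $\cG''=\Gamma$. Its Legendre transform $\cG^*$ in the second variable satisfies
$\partial_q\cG^*=-\partial_q\cG$ and $\cG^{*\prime\prime}=1/\cG''$ at conjugate
points. Therefore
\begin{equation}\label{MA}
\partial_q\cG=\tfrac12\log\cG'',\qquad\partial_q\cG^*=\tfrac12\log\cG^{*\prime\prime}.
\end{equation}
The \emph{renormalized friction} and its primitive are
\[
\Gamma_a(r)=\Gamma(a\Lambda,r),\qquad G_a(r)=\cG'(a\Lambda,r).
\]

Finally, let $B$ be a Brownian motion independent of $N$, and let
\[
d\Xi_q=\Gamma(a\Lambda-q,\Xi_q)^{-1/2}\,dB_q,\qquad\Xi_0=b .
\]
We denote by $\pi_b$ the law of $\Xi_{a\Lambda}+\sigma(\Xi_{a\Lambda})N$, and we set
$\bar\varphi(b)=\int\varphi\,d\pi_b$ and $\bar f(x,b)=\int f(x,\cdot)\,d\pi_b$. By
\eqref{MA}, the processes $\Xi_q$ and $\cG'(a\Lambda-q,\Xi_q)$ are martingales
with cross variation $q$. Together with \eqref{selfconsistent}, this gives
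\begin{equation}\label{moments}
\int r\,\pi_b(dr)=b,\qquad\bar g(b)=G_a(b),\qquad\int(r-b)\,g(r)\,\pi_b(dr)=\Lambda .
\end{equation}

\subsection{Statement of the main results}

\begin{Theorem}\label{main1}
Let $b\in\R$ and $\psi\in C_c^\infty(\R\times\T^2)$.
\begin{enumerate}
\item For every Lipschitz function $\varphi$,
\[
\lim_{\e\to0}\E\big|\langle\varphi(U_\e^b)-\bar\varphi(b),\psi\rangle\big|=0 .
\]
In particular, the law of $U^b_\e(t,x)$ converges to $\pi_b$.
\item If $v$ is the stationary solution of \eqref{EW}, then
\[
\lim_{\e\to0}\E\big|\langle\delta^{-1}(U_\e^b-b)-v,\psi\rangle\big|^2=0 .
\]
\end{enumerate}
\end{Theorem}

The second result concerns the Dirichlet problem. Stationary solutions are
understood to have finite second moments. Under \eqref{small} they exist for
all $\mu\geq0$, by \cite{CXie}.

\begin{Theorem}\label{main2}
Let $u_\e$ solve \eqref{wave} in $\cO$. For every $T>0$, every Lipschitz function
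$\varphi$ and every $\psi\in L^2((0,T)\times\cO)$, we have
\begin{equation}\label{LLN}
\lim_{\e\to0}\,\langle\varphi(u_\e)-\bar\varphi(u),\psi\rangle=0\quad\text{in probability}
\end{equation}
in each of the following cases.
\begin{enumerate}
\item The initial datum is a fixed $(\mathfrak u_0,\mathfrak v_0)\in H^1\times H$, and $u$ is the unique
solution in $L^2(0,T;H)$ of
\begin{equation}\label{limit}
\partial_tG_a(u)=\Delta u+\bar f(x,u),\qquad u|_{\partial\cO}=0,
\end{equation}
understood in $H^{-2}$, with $G_a(u(0))=g(\mathfrak u_0)$.
\item Condition \eqref{small} holds, $u_\e$ is stationary, and $u=u_a^*$ is the unique solution in
$H^1$ of $\Delta u+\bar f(x,u)=0$.
\end{enumerate}
\end{Theorem}

When $a=1$, all these limits coincide with those of the massless equation
\eqref{heat}. The last result shows that this condition is sharp.

\begin{Theorem}\label{main3}
Assume that $\gamma$ is not constant and has a limit at $+\infty$. Then the
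functions $\Gamma_a$, $a\in[0,1]$, are pairwise distinct. Moreover, if $a<1$
there is a function $f$ satisfying \eqref{small} such that
\[
\liminf_{\e\to0}\,\mathcal W(\nu_{\mu_\e,\e},\nu_{0,\e})>0 .
\]
\end{Theorem}

\begin{Remark}
The invariant measure of \eqref{EW} is the Gaussian free field with covariance
$(2\Gamma_a(b)A)^{-1}$. Thus a vanishing mass changes the temperature of the
limit. If $\gamma$ is constant, then $\Gamma_a=\gamma$ for all $a$, consistently
with \cite{FHI,Zine}. We do not treat multiplicative noise, or the fluctuations
around \eqref{limit}.
\end{Remark}

\section{Some uniform bounds}

We fix $b$ and write $U=U^b$ and $\rho=g(U)$.

\begin{Lemma}\label{balance}
We have $\E U=b$ and, for every bounded, real and even function $m$ on $\mathbb Z^2$,
\begin{equation}\label{modes}
\E\big[(U-b)\,m\rho\big]=\frac{\delta^2}{8\pi^2}\sum_{|k|\leq1/\e}\frac{m(k)}{1+|k|^2}.
\end{equation}
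In particular, $\E[(U-b)\rho]\to\Lambda$ and $\|U\|_2+\|\rho\|_2\leq c$. Moreover,
\begin{equation}\label{twopoint}
\E\big[(U^b-U^{b'})(g(U^b)-g(U^{b'}))\big]=(b-b')\,\E\big[g(U^b)-g(U^{b'})\big].
\end{equation}
\end{Lemma}

\begin{proof}
Taking expectations in \eqref{torus} gives $\E U=b$. Since $\E|\eta_k|^2$ and
$\E|(U-b)_k|^2$ do not depend on time, It\^o's formula gives
\[
2(1+|k|^2)\operatorname{Re}\E\big[(U-b)_k\,\overline{\eta_k}\big]=\frac{\delta^2}{4\pi^2}\,1_{|k|\leq1/\e},
\qquad\operatorname{Re}\E\big[(U-b)_k\,\overline{(\eta-\rho)_k}\big]=0 .
\]
Summing over $k$ we obtain \eqref{modes}. The $L^2$ bound follows from
$\E[(U-b)\rho]=\E[(U-b)(g(U)-g(b))]\geq\gamma_0\|U-b\|_2^2$. The same computation for
$(U^b-b)-(U^{b'}-b')$, whose equation has no noise, gives \eqref{twopoint}.
\end{proof}

We now introduce the scales
\[
K=\log\frac1{\mu+\delta},\qquad s_0=K^2\max(\mu,\e^2),\qquad s_1=K^{-2},\qquad
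\lambda=\frac{\delta^2}{8\pi},\qquad q(s)=\lambda\log\frac s{s_0}.
\]
We have $K\to\infty$ and $K^4(\mu+\delta)\to0$. Hence $s_0<s_1$ for small $\e$, and
$q(s_1)\to a\Lambda$. For $s>0$ we set $U_s=e^{s\Delta}U$ and
$\eta_s=e^{s\Delta}\eta$, and similarly for $\rho$ and $W^\e$. We also define
\[
T_s=\exp\big(K^{-2}s^2\partial_t^2\big),\qquad S_s=T_s\,e^{s\Delta},\qquad X_s=S_sU,\qquad Y_s=S_s\rho .
\]
Thus $T_s$ averages over a Gaussian time of order $s/K$, and
\begin{equation}\label{Yeta}
Y_s=T_s\eta_s-\mu\,\partial_tX_s .
\end{equation}

\begin{Lemma}\label{scales}
We have $\|\eta_{s_0/2}\|_2\leq c$, and
\begin{equation}\label{XY}
\E\big[(X_{s_0}-b)Y_{s_0}\big]\to a\Lambda,\qquad\E\big[(X_{s_1}-b)Y_{s_1}\big]\to0 .
\end{equation}
\end{Lemma}

\begin{proof}
For $s\leq1$ and $j=0,1$, equation \eqref{torus} gives
\begin{equation}\label{increments}
s^{j/2}\big\|\nabla^j(\eta_s(t)-\eta_s(0))\big\|_2\leq|t|\,s^{j/2}\|\nabla^jA(U_s-b)\|_2+c\,\delta\sqrt{|t|/s}.
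\end{equation}
We have $\|A(U_s-b)\|_2\leq c/s$. Hence $\eta_s(0)$ is at bounded distance in
$L^2(\Omega)$ from
\[
\frac1s\int_0^s\eta_s(t)\,dt=\frac1s\int_0^s\rho_s(t)\,dt+\frac\mu s\big(U_s(s)-U_s(0)\big),
\]
which is bounded when $s\geq\mu$. Next, we use \eqref{Yeta}, the identity
$\E[(X_s-b)\partial_tX_s]=0$, and \eqref{increments} to obtain
\[
\E[(X_s-b)Y_s]=\E[(U_s-b)\,T_s^2\eta_s]=\E[(U_s-b)\eta_s]+o(1)=\E[(U_s-b)\rho_s]+o(1).
\]
By \eqref{modes}, this equals $\lambda\log(1/s)+o(1)$ for $\e^2\leq s\leq1$.
\end{proof}

\begin{Lemma}\label{dirichlet}
In both cases of Theorem \ref{main2}, for small $\e$,
\[
\E\big[\|\eta(0)\|_{H^{-1}}^2+\mu\|u_\e(0)\|_H^2\big]\leq c,\qquad\E\int_0^T\|u_\e\|_H^2\,dt\leq c_T .
\]
\end{Lemma}

\begin{proof}
Since $\|e^{ik\cdot x}\|_{H^{-1}}\leq c/(1+|k|)$, the covariance of $\delta W^\e(1)$
has bounded trace in $H^{-1}$. By \eqref{system},
\[
\frac d{dt}\,\E\big[\|\eta\|_{H^{-1}}^2+\mu\|u_\e\|_H^2\big]\leq-2\gamma_0\,\E\|u_\e\|_H^2+2\,\E\langle f(\cdot,u_\e),\eta\rangle_{H^{-1}}+c .
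\]
The first case follows by Gronwall's lemma. In the stationary case, let
$n^2=\E\|u_\e\|_H^2$ and $m^2=\E\|\eta\|_{H^{-1}}^2$. The last inequality and the
constancy of $\mu\,\E\langle\eta,u_\e\rangle_{H^{-1}}$ give
\[
\gamma_0n^2\leq\alpha_1^{-1/2}(L_fn+c)\,m+c,\qquad m^2\leq\alpha_1^{-1/2}\gamma_1\,nm+c\,\mu(1+n^2).
\]
Thus $m\leq\alpha_1^{-1/2}\gamma_1n+c\sqrt\mu\,(1+n)$, and \eqref{small} yields
$n+m\leq c$.
\end{proof}

\section{The scales below $\sqrt\mu$}

In this section $S=S_{s_0}$. We denote by $\sX$ and $\sY$ the values of $X_{s_0}$
and $Y_{s_0}$ at the origin. Expressions $S[\,\cdots]$ are evaluated at the origin,
and $\sX$ is treated in them as a constant. Our goal is the following.

\begin{Proposition}\label{bottom}
For every Lipschitz function $\varphi$, we have
$\|S[\varphi(U)]-\varphi^\flat(\sX)\|_2\to0$.
\end{Proposition}

If $a=1$, then $\varphi^\flat=\varphi$, and it is enough to observe that
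\[
\gamma_0\,S\big[(U-\sX)^2\big]\leq S\big[(U-\sX)(\rho-g(\sX))\big]=S[U\rho]-\sX\sY .
\]
The expectation of the right-hand side tends to zero by Lemmas \ref{balance} and
\ref{scales}.

In the rest of this section we assume $a<1$. We measure time in units of $\mu$ and
space in units of $\sqrt\mu$, and denote the rescaled frequencies by $(\tau,\xi)$,
with $\xi=\sqrt\mu\,k$. The symbol of $S$ becomes $\exp(-K^2(\tau^2+|\xi|^2))$. We
call a homogeneous field $F$ \emph{negligible} if $\|SF\|_1\to0$.

\begin{Lemma}\label{separation}
If $F_1$ and $F_2$ live on two sets that are symmetric about the origin and at
distance at least $1$ from each other, then $F_1F_2$ is negligible.
\end{Lemma}

\begin{proof}
We may assume that the spectra are contained in these sets. The Fourier
transform of $F_1F_2$ then vanishes in the open unit ball. Since $K\to\infty$, the
kernel of $S$ is within $o(1)$, in $L^1(\R^3)$, of a Schwartz function whose
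Fourier transform is supported in this ball. Convolution with such a function
annihilates $F_1F_2$.
\end{proof}

By the pigeonhole principle, there is $M\in[K,2K]$ such that $U$ and $\rho$ have
spectral mass at most $c/K$ in $\{M-1<|\xi|\leq M\}$. We denote by $F^<$ and $F^>$
the projections of a field on $\{|\xi|\leq M\}$ and $\{|\xi|>M\}$. Thus $U^<$ and
$\rho^<$ live on $\{|\xi|\leq M-1\}$. If $\mathfrak n$ is the rescaled noise term, then
\[
(\partial_t^2-\Delta+\mu)\,U^>+\partial_t\rho^>=\mathfrak n^> .
\]
Fix $r\in\R$, and let $\sigma=\sigma(r)$ and $\beta=\E\gamma(r+\sigma N)$. Let $z$ be
the homogeneous Gaussian solution of
\[
(\partial_t^2-\Delta+\mu)\,z+\beta\,\partial_tz=\mathfrak n^> .
\]
As in Lemma \ref{balance}, each mode $M/\sqrt\mu<|k|\leq1/\e$ of $z$ has variance
$\delta^2/(8\pi^2\beta(1+|k|^2))$. By \eqref{selfconsistent},
$\E z^2\to(1-a)\Lambda/\beta=\sigma^2$.

\begin{Lemma}\label{gauss}
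Let $\phi$ be continuous, with polynomial growth. Then $\phi(z)-\E\phi(\sigma N)$
lives on $\{|\xi|\geq3K\}$, and so $S[\phi(z)]\to\E\phi(\sigma N)$ in
$L^2(\Omega)$. If $\E\phi(\sigma N)=\E[N\phi(\sigma N)]=0$, then $\phi(z)$ also
lives on $\{\,||\tau|-|\xi||\geq K\}$.
\end{Lemma}

\begin{proof}
Let $\tilde z=z/\|z\|_2$, and let $\nu$ be its spectral measure. We have
$\|\phi(z)-\phi(\sigma\tilde z)\|_2\to0$. The $n$-th normalized Hermite polynomial of
$\tilde z$ has spectral measure $\nu^{*n}$. Expanding $\phi(\sigma\,\cdot)$, we are
reduced to studying, for fixed $n$, the sum $(\tau,\xi)$ of $n$ independent vectors
$(\tau_j,\xi_j)$ of law $\nu$. We must show that $|\xi|/K\to\infty$ in
probability if $n\geq1$, and that $||\tau|-|\xi||/K\to\infty$ in probability if
$n\geq2$.

The law of $k_j=\xi_j/\sqrt\mu$ is proportional to $(1+|k|^2)^{-1}$ on
$M/\sqrt\mu<|k|\leq1/\e$. Hence the direction of $\xi_j$ is asymptotically uniform on
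the circle, and $\log|\xi_j|/\log(1/\e)$ is asymptotically uniform on $[0,1-a]$.
Given $\xi_j$, and with $\varpi^2=|\xi_j|^2+\mu$, the density of $\tau_j$ is
\[
\frac{\beta\varpi^2}{\pi\big((\varpi^2-\tau^2)^2+\beta^2\tau^2\big)}\leq\frac{\beta}{\pi(|\tau|-\varpi)^2},
\]
so that $|\tau_j|-|\xi_j|$ is bounded in probability.

Order the vectors so that $|\xi_1|\geq|\xi_2|\geq\cdots$. Since
$\log K=o(\log(1/\e))$, all the ratios $|\xi_j|/|\xi_{j+1}|$ and $|\xi_n|/K$ tend to
infinity in probability. This proves the first claim. For $n\geq2$, if $\vartheta$
is the angle between $\xi_1$ and $\xi_2$, we have in probability
\[
|\xi|=|\xi_1|+|\xi_2|(\cos\vartheta+o(1)),\qquad|\tau|=|\xi_1|+|\xi_2|(\pm1+o(1)).
\]
As $(1-|\cos\vartheta|)^{-1}$ is bounded in probability, the second claim follows.
\end{proof}

We now set
\[
w=U^>-z,\qquad\theta=\rho^>-\beta z,\qquad R=g(r+z)-g^\flat(r)-\beta z .
\]

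\begin{Lemma}\label{products}
The products $w\theta$, $wR$, $w\rho^<$, $U^<\theta$ and $U^<R$ are negligible.
\end{Lemma}

\begin{proof}
The fields $w$ and $\theta$ are bounded in $L^2(\Omega)$, have spectrum in
$\{|\xi|>M\}$, and satisfy
\begin{equation}\label{wtheta}
(\partial_t^2-\Delta+\mu)\,w+\partial_t\theta=0 .
\end{equation}
Let $\mathcal C=\{|\xi|>M,\ ||\tau|-|\xi||\leq K/2\}$. On
$\{|\xi|>M\}\setminus\mathcal C$ we have $||\xi|^2+\mu-\tau^2|\geq K|\tau|/2$. By
\eqref{wtheta}, $w$ lives on $\mathcal C$. By the choice of $\beta$, both parts of Lemma
\ref{gauss} apply to $R$. Lemma \ref{separation} therefore settles the last four
products.

Let $\tilde w$ and $\tilde\theta$ be the projections of $w$ and $\theta$ on
$\{|\tau|\geq|\xi|/4\}$. The complement of this set is at distance at least $K/5$
from $\mathcal C$. Hence $\|w-\tilde w\|_2\to0$ and $w(\theta-\tilde\theta)$ is
negligible. Let $p=\partial_t^{-1}\tilde w$. Then $p$, $\partial_tp$ and $\nabla p$ are
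bounded in $L^2(\Omega)$, and $\tilde\theta=-(\partial_t^2-\Delta+\mu)p$. It follows that
\[
\tilde w\,\tilde\theta=-\tfrac12\,\partial_t\big(|\partial_tp|^2+|\nabla p|^2+\mu p^2\big)+\operatorname{div}(\partial_tp\,\nabla p)
\]
in the sense of distributions, as one checks by truncating the frequencies. Moving the
derivatives onto the kernel of $S$, we get $\|S[\tilde w\tilde\theta]\|_1\leq c/K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bottom}]
The variables $SU^<-\sX$, $S\rho^<-\sY$, $Sw$, $S\theta$ and $SR$ tend to zero in
$L^2(\Omega)$. Let $\mathsf C$ be any random variable that is bounded in $L^2(\Omega)$,
treated as a constant like $\sX$. We write
\[
U-\sX-z=(U^<-\sX)+w,\qquad\rho-\mathsf C-\beta z-R=(\rho^<-\mathsf C)+\theta-R .
\]
Expanding the product and using Lemma \ref{products}, we obtain
\begin{equation}\label{expand}
S\big[(U-\sX-z)(\rho-\mathsf C-\beta z-R)\big]=\mathsf D+o(1)\quad\text{in }L^1(\Omega),
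\end{equation}
where $\mathsf D=S[U^<\rho^<]-\sX\sY$ does not depend on $r$. By \eqref{modes} we have
$\E[(U^<-b)\rho^<]\to a\Lambda$, so that $\E\mathsf D\to0$ by \eqref{XY}.

Fix $\kappa>0$. By the Arzel\`a--Ascoli theorem, there are a finite Borel partition
$(I_i)$ of $\R$ and points $r_i\in I_i$ such that, for $r\in I_i$, $y\in\R$ and
$\phi\in\{g,\varphi\}$,
\begin{equation}\label{partition}
|\sigma(r)-\sigma(r_i)|\leq\kappa,\qquad|\phi(r+y)-\phi(r)-\phi(r_i+y)+\phi(r_i)|\leq\kappa(1+y^2).
\end{equation}
Let $z_i$, $\beta_i$ and $R_i$ correspond to $r_i$. On the event $\{\sX\in I_i\}$ we set
\[
V=S\big[(U-\sX-z_i)^2\big],\qquad\mathsf C=g(\sX)-g(r_i)+g^\flat(r_i).
\]
On this event, $g(\sX+z_i)$ differs from $\mathsf C+\beta_iz_i+R_i$ by at most
$\kappa(1+z_i^2)$. The monotonicity of $g$ and \eqref{expand} give
\[
\gamma_0V\leq S\big[(U-\sX-z_i)(\rho-g(\sX+z_i))\big]\leq\mathsf D+o(1)+\frac{\gamma_0}2V+\frac{\kappa^2}{2\gamma_0}\,S\big[(1+z_i^2)^2\big].
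\]
By Lemma \ref{gauss}, the last average converges to a constant that is bounded
independently of $i$ and $\kappa$. Summing over the finitely many events, we get
$\limsup\E V\leq c\kappa^2$. Finally, by \eqref{partition}, on $\{\sX\in I_i\}$ we have
\[
\big|S[\varphi(U)]-\varphi^\flat(\sX)\big|\leq c\sqrt V+\big|S[\varphi(r_i+z_i)]-\varphi^\flat(r_i)\big|+c\,\kappa\big(1+S[z_i^2]\big).
\]
Lemma \ref{gauss} now gives
$\limsup\|S[\varphi(U)]-\varphi^\flat(\sX)\|_2\leq c\kappa$, and $\kappa$ is arbitrary.
\end{proof}

\section{The scales above $\sqrt\mu$}

We return to the original units, and allow any $a\in[0,1]$. For a family of random
variables indexed by $s$, we set
\[
\trn{F_s}_p=\Big(\int_{s_0}^{s_1}\|F_s\|_p^p\,\frac{ds}s\Big)^{1/p}.
\]
For any family of Fourier multipliers $m_s$, Fubini's theorem gives
\begin{equation}\label{square}
\trn{m_sF}_2^2\leq\|F\|_2^2\,\sup_{\tau,k}\int_{s_0}^{s_1}|m_s(\tau,k)|^2\,\frac{ds}s .
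\end{equation}
We apply this to $F=U$ and to $F=\eta_{s_0/2}$, and obtain
\begin{equation}\label{squares}
\begin{gathered}
\trn{\sqrt s\,\nabla U_s}_2+\trn{s^{3/2}\nabla AU_s}_2+\trn{Ks\,\Delta U_{Ks}}_2+\trn{\sqrt{Ks}\,\nabla\eta_{Ks}}_2\leq c,\\
\trn{\eta_s-\eta_{Ks}}_2^2\leq c\log K .
\end{gathered}
\end{equation}
We also have $\trn{\delta}_2+\trn{\lambda}_1+\trn{Ks}_2\leq c$.

Let $\mathcal B_s=[0,Ks]\times[0,\sqrt{Ks}\,]^2$. We denote by $\Av_s$ the average over
this box, and by $O_s$ the sum of the oscillations of $X_s$ and $Y_s$ on it. The next lemma contains
the local energy balance.

\begin{Lemma}\label{local}
We have $\trn{2s\Av_s(\nabla X_s\cdot\nabla Y_s)-\lambda}_1\to0$ and
$\lambda\trn{O_s}_1\to0$.
\end{Lemma}

\begin{proof}
\emph{Step 1.} Let $\zeta=\eta_s-\eta_{Ks}$ and
$Q_s=2s\,\nabla U_s\cdot\nabla\eta_s$. For fixed $x$, It\^o's formula gives
\begin{align*}
d\zeta^2={}&2\Big(\operatorname{div}(\zeta\nabla U_s)-\nabla\eta_s\cdot\nabla U_s+\nabla\eta_{Ks}\cdot\nabla U_s-\zeta\,(\Delta U_{Ks}+U_s-U_{Ks})\Big)dt\\
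&+\delta^2n_s\,dt+2\delta\,\zeta\,d(W^\e_s-W^\e_{Ks}).
\end{align*}
Here, since $s\geq K^2\e^2$ and $Ks\leq1/K$,
\[
n_s=\frac1{4\pi^2}\sum_{|k|\leq1/\e}\big(e^{-s|k|^2}-e^{-Ks|k|^2}\big)^2=\frac{1+o(1)}{8\pi s},
\]
uniformly in $s\in[s_0,s_1]$. We multiply by $s$ and average over $\mathcal B_s$. The
time derivative and the divergence give boundary terms, and the stochastic
integral is estimated by the It\^o isometry. By homogeneity,
\begin{align*}
\|\Av_sQ_s-s\delta^2n_s\|_1\leq{}&\frac cK\,\|\zeta\|_2\big(\|\zeta\|_2+\|Ks\,\Delta U_{Ks}\|_2+Ks\big)\\
&+\frac c{\sqrt K}\Big(\big(\|\zeta\|_2+\|\sqrt{Ks}\,\nabla\eta_{Ks}\|_2\big)\|\sqrt s\,\nabla U_s\|_2+\delta\|\zeta\|_2\Big).
\end{align*}
By \eqref{squares} and the Cauchy--Schwarz inequality,
$\trn{\Av_sQ_s-\lambda}_1\to0$.

\emph{Step 2.} At the origin,
$\nabla X_s\cdot\nabla Y_s-T_s(\nabla U_s\cdot\nabla\eta_s)$ is the average of
$\nabla U_s(t)\cdot(\nabla Y_s(0)-\nabla\eta_s(t))$ over a Gaussian time $t$ of order
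$s/K$. We use \eqref{Yeta} and \eqref{increments}, and the fact that the symbol of
$\mu\,\partial_tT_s$ is bounded by $\mu K/s\leq1/K$. This gives
\[
\|2s\nabla X_s\cdot\nabla Y_s-T_sQ_s\|_1\leq\frac c{\sqrt K}\|\sqrt s\,\nabla U_s\|_2\big(\|s^{3/2}\nabla AU_s\|_2+\delta+\|\sqrt s\,\nabla U_s\|_2\big).
\]
The operators $T_s$ and $\Av_s$ commute, preserve constants and are contractions in
$L^1(\Omega)$. Hence the first claim follows from \eqref{squares} and Step 1.

\emph{Step 3.} On the unit cube of $\R^3$, the oscillation of a function is bounded by
the $L^2$ norms of its first and second derivatives. After rescaling
$\mathcal B_s$ to this cube, the corresponding multipliers are bounded by
\[
(Ks|\tau|)^j\,(\sqrt{Ks}\,|k|)^l\,e^{-s|k|^2-(s\tau/K)^2},\qquad1\leq j+l\leq2 .
\]
By \eqref{square} we get $\trn{O_s}_2\leq cK^4$. Hence
$\lambda\trn{O_s}_1\leq\trn{\lambda}_2\trn{O_s}_2\leq c\,\delta K^4\to0$.
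\end{proof}

Fix $\varphi\in C_b^\infty(\R)$, and let $F$ be the bounded solution of
\[
\partial_qF=\frac{F''}{2\Gamma},\qquad F(0,\cdot)=\varphi^\flat .
\]
Its derivatives are bounded for bounded $q$, and $F(a\Lambda,b)=\bar\varphi(b)$ by It\^o's
formula. Let $\chi=\chi_\e$ be a homogeneous field which is bounded, together with
its first and second derivatives, by a deterministic constant independent of $\e$. It need not
be adapted. For $\kappa\in\R$ we define
\[
J_\kappa(s)=\E\big[\cG(q(s),X_s)+\kappa\,\chi F(q(s),X_s)+\cG^*(q(s),Y_s)\big].
\]

\begin{Lemma}\label{convex}
For every fixed $\kappa$ of sufficiently small modulus,
\[
J_\kappa(s_0)-J_\kappa(s_1)\geq a\Lambda-c\,\kappa^2-o(1),
\]
where $c$ does not depend on $\kappa$.
\end{Lemma}

\begin{proof}
Let $\Phi=\cG+\kappa\chi F$, with $\kappa$ so small that $\Phi''\geq\gamma_0/2$, and set
\[
h=\big(\Phi''(q(s),X_s)\,\cG^{*\prime\prime}(q(s),Y_s)\big)^{1/2}.
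\]
This is a bounded Lipschitz function of $(X_s,Y_s,\chi)$. By \eqref{MA} and the equation
for $F$, we have $\partial_q\Phi\leq\frac12\log\Phi''+c\kappa^2$. Therefore
\begin{equation}\label{logh}
\partial_q\Phi(q(s),X_s)+\partial_q\cG^*(q(s),Y_s)\leq\log h+c\kappa^2\leq h-1+c\kappa^2 .
\end{equation}
Both $X_s$ and $Y_s$ solve $\partial_sZ=L_sZ$, with $L_s=\Delta+2K^{-2}s\,\partial_t^2$.
We differentiate $J_\kappa$ and integrate by parts, using homogeneity. The terms in
$|\partial_tX_s|^2$ and $|\partial_tY_s|^2$ have a favorable sign, and the term
$\kappa\,\E[F\,L_s\chi]$ is bounded. By \eqref{logh},
\begin{align*}
-s\frac{dJ_\kappa}{ds}&\geq s\,\E\big[\Phi''\,|\nabla X_s|^2+\cG^{*\prime\prime}\,|\nabla Y_s|^2\big]-\lambda(\E h-1+c\kappa^2)-cs\\
&\geq2s\,\E\big[h\,|\nabla X_s|\,|\nabla Y_s|\big]-\lambda(\E h-1+c\kappa^2)-cs .
\end{align*}
Let $h_-$ be the infimum of $h$ over $\mathcal B_s$, so that
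$h_-\geq h(0,0)-c(O_s+K^{-1/2})$. By homogeneity,
\begin{align*}
2s\,\E\big[h\,|\nabla X_s|\,|\nabla Y_s|\big]&\geq\E\big[h_-\,2s\Av_s(\nabla X_s\cdot\nabla Y_s)\big]\\
&\geq\lambda\,\E h-c\lambda\big(\E O_s+K^{-1/2}\big)-c\,\|2s\Av_s(\nabla X_s\cdot\nabla Y_s)-\lambda\|_1 .
\end{align*}
The two terms $\lambda\,\E h$ cancel. We integrate against $ds/s$, and conclude by Lemma
\ref{local} and $q(s_1)\to a\Lambda$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}

\subsection{Proof of the first part of Theorem \ref{main1}}

Since $\gamma_1^{-1}\leq\cG^{*\prime\prime}\leq\gamma_0^{-1}$, the gap
$\mathfrak g(s)=J_0(s)-\E[X_sY_s]$ is bounded above and below by positive multiples of
\[
\|Y_s-\cG'(q(s),X_s)\|_2^2 .
\]
We have $\cG'(0,\cdot)=g^\flat$, so $\mathfrak g(s_0)\to0$ by Proposition \ref{bottom}. By
\eqref{XY} and $\E Y_s=\E\rho$, we have
$\E[X_{s_0}Y_{s_0}]-\E[X_{s_1}Y_{s_1}]\to a\Lambda$. Hence Lemma \ref{convex} with
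$\kappa=0$ reads $\mathfrak g(s_1)\leq\mathfrak g(s_0)+o(1)$. We conclude that
\begin{equation}\label{rigid}
\mathfrak g(s_1)\to0,\qquad J_0(s_0)-J_0(s_1)\to a\Lambda .
\end{equation}
As $\E X_{s_1}=b$, it follows from \eqref{rigid} and \eqref{XY} that
\[
\gamma_0\|X_{s_1}-b\|_2^2\leq\E\big[(X_{s_1}-b)\,\cG'(q(s_1),X_{s_1})\big]=\E\big[(X_{s_1}-b)Y_{s_1}\big]+o(1)\to0 .
\]
We now subtract \eqref{rigid} from the inequality of Lemma \ref{convex} and obtain
\[
\kappa\,\E\big[\chi\big(\varphi^\flat(X_{s_0})-\bar\varphi(b)\big)\big]\geq-c\kappa^2-o(1).
\]
Since $\kappa$ is arbitrarily small and of either sign, this expectation tends to
zero. Moreover, $S_{s_0}$ is self-adjoint and $S_{s_0}\chi-\chi\to0$ uniformly. By Proposition
\ref{bottom},
\[
\E\big[\chi\big(\varphi(U)-\bar\varphi(b)\big)\big]\to0 .
\]
Let $Z=\langle\varphi(U)-\bar\varphi(b),\psi\rangle$, and choose for $\chi$ the
convolution of the homogeneous field $\operatorname{sign}Z$ with $\psi$. The last
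expectation then equals $\E|Z|$. This proves the claim for
$\varphi\in C_b^\infty$. A Lipschitz function can be approximated by such functions
with an error at most $(1+r^2)/n$, and $\|U\|_2\leq c$, so the general case
follows.\qed

\subsection{Compensated compactness}

\begin{Lemma}\label{divcurl}
Let $w_\e\rightharpoonup w$ and $\theta_\e\rightharpoonup\theta$ in $L^2_{\rm loc}$ of
an open subset of $\R\times\T^2$. If
$\mu_\e\partial_t^2w_\e+\partial_t\theta_\e-\Delta w_\e$ is bounded in $L^2_{\rm loc}$, then
$w_\e\theta_\e\to w\theta$ in the sense of distributions.
\end{Lemma}

\begin{proof}
It suffices to test against $\chi^2$, where $\chi$ is a test function. Let $\hat w$ and
$\hat\theta$ be the Fourier transforms of $\chi w_\e$ and $\chi\theta_\e$. Then
\[
(|k|^2-\mu\tau^2)\,\hat w+i\tau\,\hat\theta=(1+|k|+\mu|\tau|)\,E,
\]
with $E$ bounded in $L^2$. Fix $n\geq1$. In the region $|\tau|\geq n(1+|k|)$, we multiply by
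$\overline{\hat w}$ and take imaginary parts, which gives
$|\operatorname{Re}(\hat\theta\,\overline{\hat w})|\leq(n^{-1}+\mu)|E||\hat w|$.
In the region $|\tau|<n(1+|k|)$, $|k|\geq n^2$, we have
$|k|^2-\mu\tau^2\geq|k|^2/2$ for small $\e$, and so
$|\hat w|\leq c\,n^{-1}(|\hat\theta|+|E|)$. These two regions contribute
$O(n^{-1}+\mu)$ to $\int\operatorname{Re}(\hat\theta\,\overline{\hat w})$. The remaining
region is bounded, and there $\hat w$ and $\hat\theta$ converge pointwise and
boundedly. We conclude by Plancherel's theorem, letting $n\to\infty$.
\end{proof}

We shall combine this with Minty's observation: if $G$ is continuous, then
\begin{equation}\label{minty}
(x-r)(y-G(r))\geq0\ \text{ for all }r\in\mathbb Q\quad\Longrightarrow\quad y=G(x).
\end{equation}
The next lemma allows us to argue along deterministic sequences.

\begin{Lemma}\label{samples}
Let $\mathcal A\subset\R$ be countable, and let $E_\e$ be events with
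$\mathbb P(E_\e)\geq p>0$. There are $\omega_\e\in E_\e$ such that, for every
$b\in\mathcal A$, the functions $|U_\e^b(\omega_\e)|^2$ are locally equi-integrable, and
$U_\e^b(\omega_\e)$ generates the Young measure $\pi_b$.
\end{Lemma}

Recall that, by \cite{Ball}, this implies
$\varphi(x,U_\e^b(\omega_\e))\rightharpoonup\int\varphi(x,\cdot)\,d\pi_b$ in
$L^2_{\rm loc}$, for every Carath\'eodory function $\varphi$ of linear growth.

\begin{proof}
The nonnegative variables $(U^b_\e-b)(g(U^b_\e)-g(b))$ converge in law. By Lemma
\ref{balance} and \eqref{moments}, their expectations converge to the expectation of the
limit. Hence the variables $|U_\e^b|^2$ are uniformly integrable. By Markov's inequality, there
are numbers $R_{b,n}$, independent of $\e$, such that outside an event of probability $p/2$
\[
\int_{-n}^n\int_{\T^2}|U_\e^b|^2\,1_{|U_\e^b|>R_{b,n}}\leq\frac1n\qquad\text{for all }b\in\mathcal A,\ n\geq1 .
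\]
Convergence of the Young measures amounts to the convergence of countably many
quantities $\langle\varphi(U_\e^b),\psi\rangle$. These converge in probability, by the
first part of Theorem \ref{main1}. So they converge along any choice of
$\omega_\e$ that avoids a further event of probability $o(1)$.
\end{proof}

\subsection{Proof of the second part of Theorem \ref{main1}}

Let $\Gamma_*=\Gamma_a(b)$, and define the centered fields
\[
v_\e=\delta^{-1}(U-b),\qquad\mathfrak r_\e=\delta^{-1}\big(g(U)-\E g(U)\big)-\Gamma_*v_\e .
\]
By Proposition \ref{exist} and \eqref{Poincare}, for every test function $\psi$,
\begin{equation}\label{variance}
\|\langle v_\e,\psi\rangle\|_2+\|\langle\mathfrak r_\e,\psi\rangle\|_2\leq c\,\|\psi\|_{L^2}.
\end{equation}

\emph{Step 1.} We claim that $Z_\e=\langle\mathfrak r_\e,\psi\rangle\to0$ in
$L^2(\Omega)$. By \eqref{Poincare}, it is enough to prove that the bounded variables
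$\|DZ_\e\|_{L^2}$ tend to zero in probability.

Let $\ell$ belong to a countable dense subset of the unit ball of
$L^2(\R\times\T^2)$. The difference quotients of $v_\e$ in the direction $\ell$ are
bounded in $L^2(\R\times\T^2)$. Those of $g(U)/\delta$ are obtained by multiplying them by
bounded functions that converge in measure to $\gamma(U)$. Taking a weak limit
point, we find almost surely a function $w$ such that
\begin{equation}\label{linearized}
\|w\|_{L^2}\leq c,\qquad\big\|\mu\,\partial_t^2w+\partial_t(\gamma(U)w)+Aw\big\|_{L^2}\leq1,
\end{equation}
and $\langle DZ_\e,\ell\rangle=\langle(\gamma(U)-\Gamma_*)w,\psi\rangle$.

Suppose that the claim fails. Along a subsequence, we can then choose samples as in
Lemma \ref{samples}, with $\mathcal A=b+\mathbb Q$, and functions $w_\e$ satisfying
\eqref{linearized}, such that
\begin{equation}\label{contra}
|\langle(\gamma(U)-\Gamma_*)w_\e,\psi\rangle|\geq p>0 .
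\end{equation}
Let $\mathcal Q$ be a bounded open set containing the support of $\psi$. We may assume that
$w_\e\rightharpoonup w$ and $\gamma(U)w_\e\rightharpoonup\theta$, and that the distribution of
$w_\e$ under the Lebesgue measure on $\mathcal Q$ converges weakly to a measure $\mathfrak m$. This
measure has a finite second moment. For rational $h>0$, define $\phi_h$ and
$\beta_h\in[\gamma_0,\gamma_1]$ by
\[
\phi_h=\frac{U^{b+h}-U^b}h,\qquad\beta_h=\int_0^1\gamma(U^b+yh\phi_h)\,dy .
\]
Then $\beta_h\phi_h=(g(U^{b+h})-g(U^b))/h$, so that
\[
\phi_h\rightharpoonup1,\qquad\beta_h\phi_h\rightharpoonup\Gamma^h:=\frac{G_a(b+h)-G_a(b)}h .
\]
The noise cancels in the equation for $\phi_h$, and Lemma \ref{divcurl} gives
$\beta_h\phi_h^2\to\Gamma^h$ in the sense of distributions. Hence
$\limsup_\e\|\phi_h\|_{L^2(\mathcal Q)}\leq c$, uniformly in $h$.

For $r\in\R$, completing the square gives
\begin{equation}\label{completed}
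(w_\e-r\phi_h)\big(\gamma(U)w_\e-r\beta_h\phi_h\big)\geq-|r|\,|w_\e|\,d_h,\qquad
d_h:=\big(\sqrt{\gamma(U)}-\sqrt{\beta_h}\,\big)^2|\phi_h| .
\end{equation}
By Lemma \ref{divcurl}, the left-hand side converges to
$(w-r)(\theta-r\Gamma^h)$ in the sense of distributions. We have
$d_h\leq c\min(|\phi_h|,h\phi_h^2)$. We split $\mathcal Q$ according to whether
$|w_\e|<R$, $R\leq|w_\e|\leq R'$ or $|w_\e|>R'$. The last set has measure at most
$c/R'^2$. For fixed $h$ the functions $\phi_h^2$ are equi-integrable, so its
contribution vanishes as $R'\to\infty$, uniformly in $\e$. Thus
\[
\limsup_{\e\to0}\int_{\mathcal Q}|w_\e|\,d_h\leq c\,Rh+c\Big(\int_{|y|\geq R}y^2\,\mathfrak m(dy)\Big)^{1/2}.
\]
Letting $h\to0$ and then $R\to\infty$, we deduce from \eqref{completed} that
$(w-r)(\theta-r\Gamma_*)\geq0$ almost everywhere in $\mathcal Q$. By \eqref{minty} we get
$\theta=\Gamma_*w$, which contradicts \eqref{contra}.

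\emph{Step 2.} By \eqref{variance}, both \eqref{variance} and Step 1 extend to
Schwartz test functions. Let $\tilde\psi$ be the Schwartz solution of
$-\Gamma_*\partial_t\tilde\psi+A\tilde\psi=\psi$. Since
\[
\mu\,\partial_t^2v_\e+\partial_t(\Gamma_*v_\e+\mathfrak r_\e)+Av_\e=\partial_tW^\e,
\]
we obtain, in $L^2(\Omega)$,
\[
\langle v_\e,\psi\rangle=\langle\partial_tW^\e,\tilde\psi\rangle+\langle\mathfrak r_\e,\partial_t\tilde\psi\rangle-\mu\langle v_\e,\partial_t^2\tilde\psi\rangle
\longrightarrow\langle\partial_tW,\tilde\psi\rangle .
\]
The limit equals $\langle v,\psi\rangle$.\qed

\subsection{Proof of Theorem \ref{main2}}

\emph{Step 1. The limiting equation.} By \eqref{twopoint} and Theorem \ref{main1},
every $L$-Lipschitz function $\varphi$ satisfies
\[
|\bar\varphi(b)-\bar\varphi(b')|^2\leq\frac{L^2}{\gamma_0}\,(b-b')\big(G_a(b)-G_a(b')\big)\leq\frac{L^2\gamma_1}{\gamma_0}\,|b-b'|^2 .
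\]
Let $u_1$ and $u_2$ solve \eqref{limit}, and set $\theta=G_a(u_1)-G_a(u_2)$ and
$P=\langle u_1-u_2,\theta\rangle_H$. Then
\[
\frac12\frac d{dt}\|\theta\|_{H^{-1}}^2\leq-P+L_f\Big(\frac P{\alpha_1\gamma_0}\Big)^{1/2}\|\theta\|_{H^{-1}},\qquad\|\theta\|_{H^{-1}}^2\leq\frac{\gamma_1}{\alpha_1}P .
\]
This gives uniqueness for every initial value of $G_a(u)$ in $H^{-1}$. Under
\eqref{small} we have $L_f\sqrt{\gamma_1/\gamma_0}<\alpha_1$. Hence $u_a^*$ exists and
is unique by the contraction principle, and every solution satisfies
\begin{equation}\label{decay}
\int_{T_0}^\infty\|u-u_a^*\|_H^2\,dt\leq c\,e^{-T_0/c}\,\|G_a(u(0))-G_a(u_a^*)\|_{H^{-1}}^2,\qquad T_0\geq0 .
\end{equation}

\emph{Step 2. Identification of the limit.} Fix $T$, and let $E_\e$ be events with
$\mathbb P(E_\e)\geq p>0$. By Lemmas \ref{dirichlet} and \ref{samples}, we can
choose samples $\omega_\e\in E_\e$ along which the conclusion of Lemma
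\ref{samples} holds with $\mathcal A=\mathbb Q$, the sequence $u_\e$ is bounded in
$L^2(0,T;H)$, and
\[
\|\eta(0)\|_{H^{-1}}+\sqrt\mu\,\|u_\e(0)\|_H\leq c_p,\qquad
\delta\sup_{0\leq t\leq T}|\langle W^\e(t),e_i\rangle_H|\to0\quad\text{for all }i .
\]
The constant $c_p$ does not depend on $T$. Along a subsequence, $\eta(0)$ converges weakly to some
$\eta_0$ in $H^{-1}$, and $u_\e$, $g(u_\e)$, $\varphi(u_\e)$ and $f(\cdot,u_\e)$ converge
weakly in $L^2(0,T;H)$ to limits $u$, $g_\infty$, $\varphi_\infty$ and $f_\infty$.

For $b\in\mathbb Q$, the functions $w_\e=u_\e-U^b$ and $\theta_\e=g(u_\e)-g(U^b)$ satisfy
\[
\mu\,\partial_t^2w_\e+\partial_t\theta_\e-\Delta w_\e=f(\cdot,u_\e)+U^b-b\qquad\text{in }(0,T)\times\cO .
\]
If $\varphi$ is $L$-Lipschitz, then
$\gamma_0|\varphi(u_\e)-\varphi(U^b)|^2\leq L^2w_\e\theta_\e$. By Lemma \ref{divcurl},
\eqref{moments} and weak lower semicontinuity,
\[
\gamma_0\,|\varphi_\infty-\bar\varphi(b)|^2\leq L^2\,(u-b)\big(g_\infty-G_a(b)\big)\qquad\text{a.e., for all }b\in\mathbb Q .
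\]
Letting $b\to u(t,x)$, we get $\varphi_\infty=\bar\varphi(u)$. In the same way,
$g_\infty=G_a(u)$ and $f_\infty=\bar f(\cdot,u)$.

We test \eqref{system} against $\phi(t)e_i(x)$, with $\phi$ smooth and vanishing near $T$.
The inertial term
\[
\mu\int_0^T\phi'\,\langle\partial_tu_\e,e_i\rangle_H\,dt=-\mu\,\phi'(0)\langle u_\e(0),e_i\rangle_H-\mu\int_0^T\phi''\,\langle u_\e,e_i\rangle_H\,dt
\]
and the noise term both tend to zero. Hence $u$ solves \eqref{limit} with
$G_a(u(0))=\eta_0$.

\emph{Step 3. Conclusion.} Suppose that \eqref{LLN} fails. Then there is $p>0$ such that, along a
subsequence, the event $E_\e$ on which the quantity in \eqref{LLN} exceeds $p$ in
modulus has probability at least $p$. In the first case $\eta_0=g(\mathfrak u_0)$, and
Step 2 together with uniqueness gives a contradiction. In the stationary case, we may
translate $\psi$ forward in time by any $T_0$ without changing $\mathbb P(E_\e)$, and apply Step 2
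on $(0,T_0+T)$. Since $\|\eta_0\|_{H^{-1}}\leq c_p$, estimate \eqref{decay} gives a
contradiction when $T_0$ is large.\qed

\appendix

\section{Proof of Theorem \ref{main3}}

We write $\cG_a$ for the function $\cG$ built with the exponent $a$. Let
$0\leq a<\tilde a\leq1$, and set
\[
t=(1-a)\Lambda,\qquad\tilde t=(1-\tilde a)\Lambda,\qquad h=t-\tilde t,\qquad
D(q,r)=\cG_a(q,r)-\cG_{\tilde a}(q+h,r).
\]

\emph{Step 1.} We show that $D>0$. Fix $r$, and let $\varsigma=\varsigma_t(r)$. Using
$\varsigma$ as a competitor in the definition of $\cK_{\tilde t}$, we get
\begin{equation}\label{competitor}
\cK_t(r)\geq\E\,\cK_{\tilde t}(r+\varsigma B_h)-h\big(\log\varsigma+\tfrac12\big).
\end{equation}
We apply It\^o's formula to $\cG_{\tilde a}(h-s,r+\varsigma B_s)$ and use \eqref{MA}. With
$y_s=\varsigma^2\cG_{\tilde a}''(h-s,r+\varsigma B_s)$, this gives
\[
D(0,r)\geq\frac12\,\E\int_0^h(y_s-1-\log y_s)\,ds\geq0 .
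\]
Suppose that $D(0,r)=0$. If $\tilde t=0$, then $\cG_{\tilde a}''$ is constant on
$[0,h]\times\R$, and so $\gamma$ is constant. If $\tilde t>0$, equality in
\eqref{competitor} forces $\varsigma_{\tilde t}\equiv\varsigma$. By
\eqref{selfconsistent}, a Gaussian convolution of $\gamma$ is then constant, and again
$\gamma$ is constant. Thus $D(0,\cdot)>0$.

The function $D$ is bounded for bounded $q$, because $\cG_a-\mathcal P$ and
$\cG_{\tilde a}-\mathcal P$ are. By \eqref{MA}, it solves $\partial_qD=\mathfrak a\,D''$
with a smooth coefficient $\mathfrak a\in[1/(2\gamma_1),1/(2\gamma_0)]$. By the strong maximum principle,
$D(a\Lambda,\cdot)>0$.

\emph{Step 2.} Let $\gamma_\infty$ be the limit of $\gamma$ at $+\infty$. By \eqref{K},
\eqref{selfconsistent} and \eqref{Kpp}, as $r\to+\infty$,
\[
\cK_t(r)-\mathcal P(r)\to\frac t2\log\gamma_\infty,\qquad\cK_t''(r)\to\gamma_\infty .
\]
Equation \eqref{logdiff} is a linear equation for $\Gamma$ with bounded diffusion and drift
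coefficients. Its probabilistic representation gives
$\Gamma(q,r)\to\gamma_\infty$ for each $q$. Therefore
$\cG_a(a\Lambda,r)-\mathcal P(r)\to\frac\Lambda2\log\gamma_\infty$, whatever the value of $a$. So
$D(a\Lambda,\cdot)$ is positive and tends to zero at $+\infty$. It cannot be affine, and
its second derivative $\Gamma_a-\Gamma_{\tilde a}$ is not identically zero.

\emph{Step 3.} Let $a<1$. Choose $b$ with $G_a(b)\neq G_1(b)$, and a function
$\phi\in C_c^\infty(\cO)$ that takes the value $b$. For $\kappa>0$ so small that
\eqref{small} holds, set
\[
f(x,r)=\kappa\,g(r)-\kappa\,G_1(\phi(x))-\Delta\phi(x).
\]
By \eqref{moments}, we have $u_1^*=\phi$ and $u_a^*\neq\phi$. By stationarity, Theorem
\ref{main2} and Lemma \ref{dirichlet}, the means of $\nu_{\mu_\e,\e}$ and $\nu_{0,\e}$
converge weakly in $H$ to $u_a^*$ and $u_1^*$, respectively. The Wasserstein distance
dominates the distance between the means. Hence
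\[
\liminf_{\e\to0}\,\mathcal W(\nu_{\mu_\e,\e},\nu_{0,\e})\geq\|u_a^*-u_1^*\|_{H^{-1}}>0 ,
\]
which completes the proof.\qed

\end{document}
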